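\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\Erw}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title[Smooth Lyapunov exponents and finitely many gaps]{Smoothness of Lyapunov exponents and finiteness of spectral gaps for typical multi-frequency co-cycles}
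\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z$ generated by a Diophantine shift or skew-shift on $\tor^\nu$, $\nu\ge2$. For almost every analytic potential, with respect to a Gaussian measure of arbitrary center and arbitrarily small variance, we prove two facts on the whole set of energies where the Lyapunov exponent is positive. First, the exponent and the integrated density of states are of class $C^\alpha$ for all $\alpha<\nu/2$, and the value $\nu/2$ is optimal. Second, the spectrum is a locally finite union of intervals. The coupling need not be large, and both facts also hold for typical smooth potentials. For almost every family of $GL(d)$ co-cycles we prove exponential large deviation estimates, which answers a question of Schlag in the typical case, and we obtain the corresponding smoothness at each gap of the Lyapunov spectrum.
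\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $T$ be a minimal homeomorphism of $\tor^\nu=\R^\nu/\Z^\nu$ for which Lebesgue measure is invariant and ergodic. Let $A(x,E)\in GL(d,K)$, with $K=\R$ or $\C$, be continuous in $x\in\tor^\nu$ and in a parameter $E$. Set $A^{(n)}_x(E)=A(T^nx,E)\cdots A(Tx,E)$. The Lyapunov exponents $\la_1\ge\dots\ge\la_d$ of this co-cycle are determined by
\[
L^{(p)}_n(E):=\frac1n\int_{\tor^\nu}\log\|\wedge^pA^{(n)}_x(E)\|\,dx\ \longrightarrow\ L^{(p)}(E)=\la_1(E)+\dots+\la_p(E).
\]
The principal example comes from the Schr\"odinger operator
\begin{equation}\label{H}
[H(x)\psi](j)=-\psi(j+1)-\psi(j-1)+V(T^jx)\psi(j),
\end{equation}
whose co-cycle is $A(x,E)=\left(\begin{smallmatrix}V(x)-E&-1\\1&0\end{smallmatrix}\right)$. In this case we write $L=\la_1$. The spectrum $\Sigma$ of $H(x)$ does not depend on $x$ and has no isolated points. The components of $\R\setminus\Sigma$ are called {\em gaps}. The integrated density of states is $N(E)=\int\langle\one_{(-\infty,E]}(H(x))\de_0,\de_0\rangle\,dx$, and the Thouless formula reads
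\begin{equation}\label{Thou}
L(E)=\int\log|E-E'|\,dN(E').
\end{equation}
See \cite{Bou,Dam} for these facts.

For one frequency and analytic $V$ the regime $L>0$ is well understood. Under suitable Diophantine conditions $L$ and $N$ are H\"older continuous \cite{GS}, and the spectrum is a Cantor set \cite{GS3,HSY}. The H\"older continuity was extended to $GL(d,K)$ by Schlag \cite{S} and by Duarte and Klein \cite{DK1}. For $\nu\ge2$ two basic questions have remained.

The first concerns regularity. The modulus of continuity obtained in \cite{GS,S,DK1,DK2} for shifts, and in \cite{BGS} for the skew-shift, is $\exp(-c|\log|E-E'||^{\sigma})$ with $\sigma<1$. This is weaker than any H\"older modulus. The cause is that the available large deviation estimates are only sub-exponential, and \cite[Section~7]{S} asks whether this can be improved. By contrast, $N$ is $C^\infty$ for independent potentials with a sufficiently regular distribution \cite{CK,ST}.

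The second concerns the shape of the spectrum. Chulaevsky and Sinai \cite{CSi} conjectured that for two frequencies and generic large smooth potentials the spectrum is an interval. Goldstein, Schlag and Voda \cite{GSV} proved this at large coupling for a class of analytic potentials (on the genericity of that class see \cite{Pi}). Kr\"uger \cite{Kr} found intervals for the skew-shift, again at large coupling.

We address both questions for typical potentials, assuming only that $L>0$. It turns out that the regularity {\em improves} with the number of frequencies.

\section{Statement of the main results}\label{sec:main}

Throughout, $T$ is either the shift $x\mapsto x+\om$ with $\om\in\tor^\nu$, or the skew-shift $x\mapsto(x_1+\om,x_2+x_1,\dots,x_\nu+x_{\nu-1})$ with $\om\in\tor$. The frequency is fixed and Diophantine: $\|k\cdot\om\|\ge c|k|^{-C}$ for all integer $k\ne0$. The word ``typical'' refers to the random function
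\begin{equation}\label{W}
W(x)=\sum_{k\in\Z^\nu}a_k\big(\xi_k\cos2\pi k\cdot x+\xi_k'\sin2\pi k\cdot x\big).
\end{equation}
Here $\xi_k,\xi_k'$ are independent standard Gaussian vectors in some $\R^q$, and
\begin{equation}\label{ak}
\sum_k(1+|k|)a_k<\infty,\qquad a_k\ge c\,e^{-C|k|^\gamma},
\end{equation}
where $\gamma=1$ if $\nu\ge2$, and $0<\gamma<1$ if $\nu=1$. The constants $c,C>0$ are arbitrary. Almost surely $W\in C^1$. If $\nu\ge2$ one may take $a_k=\eps e^{-C|k|}$, so that $W$ is analytic on as wide a strip, and as small, as one likes.

\begin{thm}\label{thm:S}
Let $V_0:\tor^\nu\to\R$ be Lipschitz, and consider \eqref{H} with $V=V_0+W$, $q=1$. Put $\calO=\{E\in\R: L(E)>0\}$. Almost surely the following hold.
\begin{enumerate}
\item[(i)] $L$ is continuous on $\R$.
\item[(ii)] $L$ and $N$ belong to the Sobolev space $H^s_{\rm loc}(\calO)$ for all $s<\frac{\nu+1}2$. In particular, they are of class $C^\alpha$ on $\calO$ for all $\alpha<\frac\nu2$.
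\item[(iii)] If $V\in C^2$, $\alpha>\frac\nu2$, and $E_0\in\calO$ is an endpoint of a gap, then neither $L$ nor $N$ is $C^\alpha$ near $E_0$.
\item[(iv)] If $\nu\ge2$, each compact subset of $\calO$ meets only finitely many gaps. Thus in $\calO$ the spectrum is a locally finite union of non-degenerate intervals.
\item[(v)] For a.e.\ $x$, the spectrum of $H(x)$ in $\calO$ is pure point with exponentially decaying eigenfunctions.
\end{enumerate}
\end{thm}

For two frequencies (ii) gives every H\"older exponent below $1$. From three frequencies on, $L$ is continuously differentiable on $\calO$ and the density of states is a continuous function there. The exponent $\nu/2$ is that of a van Hove singularity in dimension $\nu$. Large coupling removes the restriction on the energy.

\begin{cor}\label{cor:large}
Almost surely there is $\la_*$ such that the potential $\la(V_0+W)$ has $L\ge\frac12\log\la$ on $\R$ for all $\la\ge\la_*$. For a.e.\ such $\la$ the conclusions of Theorem~\ref{thm:S} hold with $\calO=\R$. In particular, if $\nu\ge2$ the spectrum is then a finite union of intervals.
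\end{cor}

The regularity theory does not use self-adjointness. Identify the $d\times d$ matrices over $K$ with $\R^q$. Let $A_0(x,E)$, $E\in\R^b$, be a matrix function which is $C^\infty$ in $E$, and locally Lipschitz in $(x,E)$ together with all its $E$-derivatives.

\begin{thm}\label{thm:G}
Let $A=A_0+W$, and let $\calE$ be the open set of those $E$ for which $A(x,E)$ is invertible for all $x$. There is $\eta>0$ such that almost surely the following hold for all $1\le p\le d$, locally uniformly in $E\in\calE$.
\begin{enumerate}
\item[(i)] For every $\de>0$ there is $c>0$ such that for all large $n$
\begin{equation}\label{LDT}
\big|\big\{x:\ \big|n^{-1}\log\|\wedge^pA^{(n)}_x(E)\|-L^{(p)}(E)\big|>\de\big\}\big|\le e^{-cn}.
\end{equation}
\item[(ii)] $0\le L^{(p)}_n-L^{(p)}\le Cn^{-\eta}$. In particular, all $\la_j$ are continuous.
\item[(iii)] Let $p<d$. Locally uniformly on $\calO_p=\{E\in\calE:\la_p>\la_{p+1}\}$ one has
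\begin{equation}\label{expan}
L^{(p)}_n(E)=L^{(p)}(E)+\frac{t(E)}n+O(e^{-cn})
\end{equation}
for some function $t\ge0$. Moreover, $L^{(p)}$ is locally H\"older on $\calO_p$, and lies in $H^s_{\rm loc}(\calO_p)$ for all $s<\frac{\nu+1}2$.
\end{enumerate}
\end{thm}

Estimate \eqref{LDT} is the one asked for in \cite[Section~7]{S}. We add three comments on the scope of these results.
\begin{itemize}
\item Since $V_0$ is arbitrary, Theorem~\ref{thm:S} holds for a prevalent set of potentials in the sense of \cite{HuSY}. This is so in $C^r$, $1\le r\le\infty$, and for $\nu\ge2$ also among the analytic functions on a given strip. The theorem says nothing about an individual potential such as $\cos2\pi x_1+\cos2\pi x_2$.
\item Exceptional potentials do exist. An analytic $V=v(x_1)$ has Cantor spectrum in $\calO$ \cite{GS3,HSY}. As gaps persist under small perturbations, this also shows that ``finitely many'' in (iv) cannot be replaced by a uniform bound. Without analyticity the exponent can be discontinuous \cite{WY}, even as a function of the energy \cite{XZ}.
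\item Avila and Damanik \cite{AD} construct a $C^0$-dense set of continuous potentials with smooth $L$, $N$ and finitely many gaps. By (iii), infinite smoothness is not the typical behavior of smooth potentials.
\end{itemize}

Varying the potential in order to remove resonances goes back to Chan \cite{Chan} and Chulaevsky \cite{Chu}. Chulaevsky and Sodin \cite{CSo} proved localization at large coupling for Gaussian ensembles of the form \eqref{W}, by means of a lower bound on the interpolation error. Lemma~\ref{lem:noise} below is a bound of that kind. A statement like (v) for generic smooth potentials was suggested in \cite{CGS}.

Our proofs use no subharmonic functions. They rest on three observations.
\begin{itemize}
\item On $n$ consecutive points of an orbit, $W$ contains white noise of amplitude $e^{-o(n)}$. This limits cancellation in matrix products, simultaneously for all $x$ and $E$, and leads to \eqref{LDT}.
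\item By the Avalanche Principle, $L$ is essentially an integral over $x$ of a function of a short orbit segment. High-order differences in $E$, with step $h$, of the integrands at $x$ and $x'$ are almost uncorrelated unless the two segments come within about $|h|$ of each other. This resembles the second moment method for occupation densities \cite{GH}.
\item At an energy inside a gap there is essentially only one resonant phase. A very short gap, however, forces an eigenvalue to cross that energy, and for $\nu\ge2$ a crossing cannot happen at a single point. The role of level sets here is in line with the heuristics of \cite{CSi,GSV}.
\end{itemize}

Section~\ref{sec:noise} contains the basic probabilistic estimates. Theorem~\ref{thm:G} is proved in Sections~\ref{sec:LDT}--\ref{sec:smooth}, Theorem~\ref{thm:S} is completed in Sections~\ref{sec:schr} and~\ref{sec:gaps}, and Corollary~\ref{cor:large} is proved in Section~\ref{sec:large}. Constants never depend on $n,x,E$. In almost sure statements they may depend on $W$.

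\section{White noise along orbits}\label{sec:noise}

We use the sup-metric on $\tor^\nu$ and write $e(t)=e^{2\pi it}$. An {\em orbit segment} of length $n$ is a set $\{Tx,\dots,T^nx\}$. We need the following properties of $T$.
\begin{enumerate}
\item[(T1)] For $n\ge1$, the maps $T^{\pm n}$ have Lipschitz constant at most $(2n)^C$, and $\dist(T^nx,x)\ge(2n)^{-C}$.
\item[(T2)] For some $0<\tau<1/\nu$, a ball of radius $r=n^{-\tau}$ contains at most $Cnr^\nu$ points of any orbit segment of length $n$.
\item[(T3)] Each $T^m$, $m\ge1$, is uniquely ergodic.
\end{enumerate}
The first is immediate. For the other two, note that $k\cdot T^jx$ is a non-constant polynomial in $j$ whose leading coefficient is Diophantine and independent of $x$. So (T3) follows from Weyl's inequality, and (T2) from Weyl's inequality and the Erd\H os--Tur\'an--Koksma inequality.

For a trigonometric polynomial $U$ put $\|U\|_*^2=\sum_k|\hat U(k)|^2a_k^{-2}$. By \eqref{ak}, $\|U\|_{C^1}\le C\|U\|_*$. The next lemma says that interpolation along an orbit has sub-exponential cost in this norm.

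\begin{lem}\label{lem:noise}
There are $\kappa\in(0,1)$ and constants $C_s$ with the following property. Let $n\ge2$, $0<\de\le1$, and let $Y$ be the union of $s$ orbit segments of length at most $n$, at mutual distance at least $\de$. Put
\[
\sigma=\de^{s-1}\exp(-C_sn^{1-\kappa}).
\]
\begin{enumerate}
\item[(a)] For each $y\in Y$ there is a real trigonometric polynomial $U_y$ which equals $1$ at $y$, vanishes on $Y\setminus\{y\}$, and has $\|U_y\|_*\le(sn\sigma)^{-1}$.
\item[(b)] The vector $(W(y))_{y\in Y}$ has the law of $X+\sigma Z$, where $Z$ is standard Gaussian in $(\R^q)^Y$ and $X$ is independent of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r=n^{-\tau}$ and $m=nr^\nu\ge1$. Call a trigonometric polynomial {\em cheap} if its degree is $O(mr^{-1}\log n)$ and its sup norm is $\exp(O(m\log n))$. For small $\kappa$, both $m\log n$ and $(mr^{-1}\log n)^\gamma$ are $O(n^{1-\kappa})$. This is where we use that $\nu\ge2$ or $\gamma<1$. By \eqref{ak} and Parseval's identity, the real part of a product of $s$ cheap polynomials has $\|\cdot\|_*\le\exp(C_sn^{1-\kappa})$.

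For $w\ne w'$ pick a coordinate $l$ which realizes their distance, and set
\[
\ell_{w,w'}(z)=\frac{e(z_l)-e(w'_l)}{e(w_l)-e(w'_l)}.
\]
This equals $1$ at $w$, vanishes at $w'$, and is bounded by $1/\dist(w,w')$. With $u=\lceil1/r\rceil$, let $\Psi(z)=\prod_{l=1}^\nu u^{-1}\sum_{j=0}^{u-1}e(jz_l)$. Then $\Psi(0)=1$, $|\Psi|\le1$, and $|\Psi(z)|\le\frac12$ if $\dist(z,0)\ge r$.

Fix $y\in Y$ and one of the segments, say $Y_0$. Let $y^*$ be a point of $Y_0$ nearest to $y$, and put $Y'=(Y_0\setminus\{y^*\})\cup\{y\}$. By (T1) and (T2), $Y'$ is $n^{-C}$-separated and has $O(m)$ points in each ball of radius $r$. For $w\in Y'$ define
\[
P_w(z)=\Psi(z-w)^t\prod_{w'\in Y',\ 0<\dist(w,w')<r}\ell_{w,w'}(z).
\]
The product over $w'$ is bounded by $n^{Cm}$. Choose an integer $t=O(m\log n)$ with $2^{-t}n^{Cm}\le\frac1{2n}$. Then $P_w$ is cheap, $P_w(w)=1$, and $|P_w|\le\frac1{2n}$ on $Y'\setminus\{w\}$. So the matrix $(P_w(w'))$ has an inverse with absolute row sums at most $2$. Hence a cheap linear combination of the $P_w$ equals $1$ at $y$ and vanishes on $Y_0\setminus\{y^*\}$. If $y\notin Y_0$, multiply it by $\ell_{y,y^*}$, at the cost of a factor $\de^{-1}$. Now take the product over the $s$ segments, and then the real part. After enlarging $C_s$ this gives (a).

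For (b) we may assume $q=1$. For real numbers $c_y$,
\[
\operatorname{Var}\sum_yc_yW(y)=\sum_ka_k^2\Big|\sum_yc_ye(k\cdot y)\Big|^2,\qquad c_{y'}=\sum_k\hat U_{y'}(k)\sum_yc_ye(k\cdot y).
\]
By Cauchy--Schwarz and (a), the variance is at least $\sigma^2\sum c_y^2$. So the covariance matrix minus $\sigma^2I$ is non-negative, and we take it as the covariance of $X$.
\end{proof}

To treat both theorems at once, write $A(x,E)=\Phi(F(x,E)+W(x))$. In Theorem~\ref{thm:G}, $\Phi$ is the identification of $\R^q$ with matrices and $F=A_0$. In Theorem~\ref{thm:S}, $\Phi(v)=\left(\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right)$ and $F=V_0-E$. For $R\ge2$ let $\calK_R\subset\R^q$ be the compact set on which $\|\Phi(v)^{\pm1}\|\le R$. Fix $p$. For a string $v=(v_1,\dots,v_n)\in\calK_R^n$ put
\[
M(v)=\wedge^p\big(\Phi(v_n)\cdots\Phi(v_1)\big),\qquad
\Gamma_j(v)=\frac{\|M(v_{j+1},\dots,v_n)\|\,\|M(v_1,\dots,v_j)\|}{\|M(v)\|}.
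\]
Thus $\Gamma_j\ge1$ measures the cancellation at the $j$-th junction, and $\Gamma_n=1$.

\begin{lem}\label{lem:cancel}
Let $0<\beta<1$ and $1\le j<n$. Uniformly in $n$ and in the other entries of $v$,
\[
\int_{\calK_R^2}\Gamma_j(v)^\beta\,dv_j\,dv_{j+1}\le C_\beta R^C.
\]
\end{lem}

\begin{proof}
Write $M(v)=P\,M(v_j,v_{j+1})\,Q$. The top singular directions of $P$ and $Q$ provide unit vectors $f,f'$ such that
\[
\|M(v)\|\ge\|P\|\,\|Q\|\,|g(v_j,v_{j+1})|,\qquad g(v,v'):=\langle M(v,v')f,f'\rangle .
\]
Hence $\Gamma_j\le R^{2p}/|g|$. The polynomial $g$ has degree at most one in each of its $2q$ real variables.

The operators $M(v,v')$, $v,v'\in\R^q$, span all operators on $\wedge^pK^d$. In the first model this is because every matrix unit is an exterior power. In the second model, with $p=1$, it is because the entries $vv'-1,\,-v',\,v,\,-1$ are linearly independent; the case $p=2$ is trivial. So $g\not\equiv0$. By compactness in $(f,f')$, some coefficient of $g$ has modulus at least $c>0$.

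Finally, $\int_{-R}^R|zt+z'|^{-\beta}dt\le C_\beta R\max(|z|,|z'|)^{-\beta}$ for $z,z'\in\C$. Apply this in each variable in turn, always retaining the term which contains the large coefficient.
\end{proof}

We shall use the two lemmas in the following combination. Let $Y,\sigma$ be as in Lemma~\ref{lem:noise}, and let $u:Y\to\R^q$ be non-random. Let $v^1,\dots,v^k$ be the strings of values of $u+W$ along $k$ disjoint orbit segments contained in $Y$, and choose a junction $j_i$ in each. Then
\begin{equation}\label{moment}
\Erw\Big[\one_{\{\text{all entries lie in }\calK_R\}}\prod_{i=1}^k\Gamma_{j_i}(v^i)^\beta\Big]\le\big(C_\beta R^C\sigma^{-2q}\big)^k.
\end{equation}
Indeed, condition on $X$, and on all $Z(y)$ except the two next to each chosen junction. The remaining entries have joint density at most $\sigma^{-2qk}$, and Lemma~\ref{lem:cancel} applies to each string.

\section{The large deviation estimates}\label{sec:LDT}

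Sections~\ref{sec:LDT}--\ref{sec:smooth} apply to both models. For an integer $R\ge2$ define the random compact set
\[
\calE_R=\{E:\ |E|\le R,\ F(x,E)+W(x)\in\calK_R\text{ for all }x\}
\]
if $\|W\|_{C^1}\le R$, and $\calE_R=\emptyset$ otherwise. Each compact subset of $\calE$ lies in some $\calE_R$. We fix $R$ and $p$, write $L_n,L$ for $L^{(p)}_n,L^{(p)}$, and put $S_n(x,E)=\log\|\wedge^pA^{(n)}_x(E)\|$. For $E,E'\in\calE_{2R}$ one has the crude bounds $|S_{n+1}-S_n|\le C$ and
\begin{equation}\label{crude}
|S_n(x,E)-S_n(x',E')|\le e^{Cn}\big(\dist(x,x')+|E-E'|\big).
\end{equation}
The central quantity is the {\em defect}
\[
D_m(x,E)=S_m(x,E)+S_m(T^mx,E)-S_{2m}(x,E)\ge0,
\]
which is $\log\Gamma_m$ for a string of length $2m$. A single defect can be of order $m$. The next proposition shows that $m^\eta$ consecutive defects together are no larger than that, whatever $x$ and $E$ are. From now on $\eta=\kappa/2$ and $k_m=\lceil m^\eta\rceil$.

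\begin{prop}\label{prop:defect}
Almost surely the following hold.
\begin{enumerate}
\item[(a)] For all $m\ge1$, $x\in\tor^\nu$ and $E\in\calE_R$,
\begin{equation}\label{sumD}
\sum_{i=0}^{k_m-1}D_m(T^{2im}x,E)\le Cm.
\end{equation}
\item[(b)] For every $\de>0$ there is $c>0$ such that $|\{x:D_m(x,E)>\de m\}|\le e^{-cm}$ for all large $m$ and all $E\in\calE_R$.
\end{enumerate}
\end{prop}

\begin{proof}
Denote the sum in \eqref{sumD} by $\mathcal D(x,E)$. For fixed $(x,E)$, apply \eqref{moment} with $\beta=\frac12$ and with $Y$ a single segment of length $2mk_m$. Since $\eta(2-\kappa)\le\kappa$,
\begin{equation}\label{expD}
\Erw\big[\one_{\{E\in\calE_{2R}\}}e^{\mathcal D(x,E)/2}\big]\le\exp\big(Ck_m(mk_m)^{1-\kappa}\big)\le e^{Cm}.
\end{equation}
Take a non-random net of mesh $e^{-C_1m}$ in $\tor^\nu\times\{|E|\le R\}$, with at most $e^{C_2m}$ points. Let $E\in\calE_R$, and let $(x',E')$ be a net point nearest to $(x,E)$. If $C_1$ and $m$ are large, then $E'\in\calE_{2R}$, and $|\mathcal D(x,E)-\mathcal D(x',E')|\le1$ by \eqref{crude} and (T1). By \eqref{expD} and Markov's inequality, for large $C_3$ the probability that $E'\in\calE_{2R}$ and $\mathcal D(x',E')>C_3m$ at some net point is at most $e^{-m}$. Borel--Cantelli gives (a) for large $m$. The remaining $m$ are absorbed into $C$.

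For (b) we may assume that $\de$ is rational. Let $\mu=e^{-cm}$. Put $\calB(E)=\{x:D_m(x,E)>\de m/2\}$ if $E\in\calE_{2R}$, and $\calB(E)=\emptyset$ otherwise. Call $(x_1,\dots,x_s)$ {\em spread} if the segments $\{T^jx_i\}_{j=1}^{2m}$ are at mutual distance at least $\mu^2$. For given $x$, the set of $x'$ such that $(x,x')$ is not spread has measure at most $8m^2\mu^2$. Choosing points one at a time, we see that if $|\calB(E)|\ge\mu$ and $m$ is large, then the spread tuples in $\calB(E)^s$ have measure at least $(\mu/2)^s$.

On the other hand, by \eqref{moment} a fixed spread tuple lies in $\calB(E)^s$ with probability at most $(C\sigma^{-2q}e^{-\de m/4})^s$, where $\sigma=\mu^{2(s-1)}\exp(-C_s(2m)^{1-\kappa})$. By Fubini's theorem and Markov's inequality,
\[
\Prob\big(|\calB(E)|\ge\mu\big)\le\big(C\mu^{-1}\sigma^{-2q}e^{-\de m/4}\big)^s\le e^{-s\de m/8}
\]
for large $m$, provided $c(1+4qs)=\de/16$. Fix $s$ with $s\de/8\ge C_2+1$. Summing over the net and applying Borel--Cantelli as before proves (b).
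\end{proof}

The rest of this section is deterministic. Since $\int D_m\,dx=2m(L_m-L_{2m})$, integrating \eqref{sumD} gives $0\le L_m-L_{2m}\le Cm^{-\eta}$. Summing over $m=2^jn$ yields
\begin{equation}\label{poly}
0\le L_n(E)-L(E)\le Cn^{-\eta},\qquad E\in\calE_R.
\end{equation}
This is Theorem~\ref{thm:G}(ii). Part (i) is contained in the next lemma, whose last assertion will be needed for the spectral results.

\begin{lem}\label{lem:LDT}
For every $\de>0$ there are $c>0$ and $k\ge1$ such that for all large $n$ and all $E\in\calE_R$:
\begin{enumerate}
\item[(a)] $S_n(x,E)\le n(L(E)+\de)$ for all $x$;
\item[(b)] $S_n(x,E)\ge n(L(E)-\de)$ outside a set of $x$ of measure at most $e^{-cn}$;
\item[(c)] for every $x$ there is $0\le j\le kn$ with $S_n(T^jx,E)\ge n(L(E)-\de)$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit $E$. Let $m_*$ and $J_*$ be large integers. Given a large $n$, choose $J$ so that $m_0:=\lfloor2^{-J}n\rfloor\in[m_*,2m_*)$. Put $m_l=2^lm_0$ and $n'=m_J$, so that $0\le n-n'\le n/m_*$. Repeated halving gives
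\begin{gather*}
S_{n'}(x)=\sum_{0\le i<2^J}S_{m_0}(T^{im_0}x)-\sum_{l=0}^{J-1}\Theta_l(x),\\
\Theta_l(x):=\sum_{0\le i<n'/(2m_l)}D_{m_l}(T^{2im_l}x).
\end{gather*}
The functions $S_{m_0}(\cdot,E)$ form a bounded equicontinuous family. So by (T3) the first sum is $n'L_{m_0}+o(n)$, uniformly in $x$ and $E$. Splitting $\Theta_l$ into groups of $k_{m_l}$ terms, we get from \eqref{sumD} that $\Theta_l\le Cm_l+Cnm_l^{-\eta}$. The levels $l<J-J_*$ therefore contribute at most $Cn(2^{-J_*}+m_*^{-\eta})$. In view of \eqref{poly}, we can fix $m_*,J_*$ so that for large $n$ and all $x$
\[
|S_n(x)-nL+\Theta(x)|\le\de n/2,\qquad\Theta:=\sum_{l=J-J_*}^{J-1}\Theta_l\ge0.
\]
This proves (a).

If $\Theta(x)>\de n/2$, then one of the fewer than $2^{J_*}$ defects $D_{m_l}$ in $\Theta(x)$ exceeds $\de m_l/J_*$. Here $m_l\ge2^{-J_*-1}n$, so Proposition~\ref{prop:defect}(b) gives (b).

Finally, for $l\ge J-J_*$ the sum $\sum_{i=0}^{k-1}\Theta_l(T^{in'}x)$ consists of at most $k2^{J_*}$ consecutive defects at scale $m_l$. For large $n$ this number is below $k_{m_l}$, so the sum is at most $Cm_l$. Hence $\sum_{i=0}^{k-1}\Theta(T^{in'}x)\le Cn$, with $C$ independent of $k$. If $k>2C/\de$, one of the terms is at most $\de n/2$. This gives (c).
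\end{proof}

\section{Rates of convergence}\label{sec:rates}

We use the Avalanche Principle of \cite{GS} in the form of \cite[Lemma~1]{S}. There is an absolute constant $C_0$ with the following property. Let $B_1,\dots,B_k$ be invertible matrices and $\mu\ge C_0k^2$. Suppose that the ratio of the two largest singular values of each $B_j$ is at least $\mu$, and that $\|B_{j+1}\|\,\|B_j\|<\mu^{1/4}\|B_{j+1}B_j\|$. Then
\begin{equation}\label{AP}
\Big|\log\|B_k\cdots B_1\|+\sum_{j=2}^{k-1}\log\|B_j\|-\sum_{j=1}^{k-1}\log\|B_{j+1}B_j\|\Big|\le\frac{C_0k}{\sqrt\mu}.
\end{equation}

\begin{proof}[Proof of \eqref{expan} and of the H\"older continuity]
Let $E$ range over a compact set on which $\la_p-\la_{p+1}\ge2g>0$. The ratio of the two largest singular values of $\wedge^pB$ equals $\|\wedge^pB\|^2/(\|\wedge^{p-1}B\|\,\|\wedge^{p+1}B\|)$. Apply \eqref{LDT} with $\de=g/20$ to these three exterior powers, at scales $n$ and $2n$. It follows that $B_j=\wedge^pA^{(n)}_{T^{(j-1)n}x}$, $1\le j\le k$, satisfy the two conditions on norms with $\mu=e^{gn}$, unless $x$ lies in a set of measure $ke^{-cn}$. On that set the left-hand side of \eqref{AP} is $O(kn)$.

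Put $t_n=n(L_n-L)$ and $c_1=\min(c,g)/5$. Integrating \eqref{AP} we obtain, for large $n$,
\begin{equation}\label{tkn}
|t_{kn}-t_n-(k-1)(t_{2n}-t_n)|\le e^{-c_1n},\qquad2\le k\le e^{c_1n}.
\end{equation}
By \eqref{poly}, $0\le t_m\le Cm^{1-\eta}$. Taking the largest admissible $k$ in \eqref{tkn} therefore gives $|t_{2n}-t_n|\le e^{-c_2n}$. Inserting this into \eqref{tkn} gives $|t_{kn}-t_n|\le e^{-c_3n}$ for $k\le n+1$. So $t_n$ and $t_{n+1}$ are both exponentially close to $t_{n(n+1)}$. Hence $t_n$ converges exponentially fast, which is \eqref{expan}. In particular,
\begin{equation}\label{local}
L=(n+1)L_{n+1}-nL_n+O(e^{-cn}).
\end{equation}
By \eqref{crude} it follows that $|L(E)-L(E')|\le e^{Cn}|E-E'|+Ce^{-cn}$. As in \cite{GS,S}, optimizing in $n$ gives H\"older continuity.
\end{proof}

\section{Smoothness of the exponents}\label{sec:smooth}

We first cut off the right-hand side of \eqref{local}, so that it is defined and bounded for every $W$. Fix $R$ and a real $\phi\in C_c^\infty(\R^b)$. Let $\chi:\R^q\to[0,1]$ be Lipschitz, equal to $1$ on $\calK_R$, and zero outside $\calK_{2R}$. Define
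\begin{gather*}
G_n(v)=\chi(v_1)\cdots\chi(v_n)\log\|M(v)\|\quad\text{on }\calK_{2R}^n,\qquad G_n=0\text{ elsewhere},\\
g_n(x,E)=\phi(E)\,G_n\big((F(T^jx,E)+W(T^jx))_{j=1}^n\big),\qquad f_n(E)=\int g_n(x,E)\,dx.
\end{gather*}
Then $|G_n|\le Cn$, and $f_n=\phi\,nL_n$ on $\calE_R$. Write $\Delta_hf(E)=f(E+h)-f(E)$.

\begin{lem}\label{lem:second}
Let $0<\eps<1$, and let $r\ge(\nu+1)/\eps$ be an integer. For all $E$, $0<|h|\le1$ and $n\ge2$,
\[
\Erw|\Delta_h^rf_n(E)|^2\le e^{Cn^{1-\kappa}}|h|^{(\nu+1)(1-\eps)}.
\]
\end{lem}

\begin{proof}
Only a bounded set of $E$ matters. We first claim that for each $x$
\begin{equation}\label{onept}
\Erw|\Delta_h^rg_n(x,E)|^2\le e^{Cn^{1-\kappa}}|h|^{1-\eps}.
\end{equation}
By the triangle inequality it suffices to treat $r=1$, to ignore $\phi$, and to change the $n$ entries one at a time. So let $v,v'$ be two non-random translates of the string $(W(T^ix))_{i=1}^n$ which differ only in the $j$-th entry, and there by $O(|h|)$. If they do not both lie in $\calK_{2R}^n$, then $|G_n(v)-G_n(v')|\le Cn|h|$, since $\chi$ is Lipschitz. If they do, then $\|M(v)-M(v')\|\le C|h|\,\Gamma_j(v)\|M(v)\|$, and likewise with $v$ and $v'$ interchanged. Thus
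\[
|G_n(v)-G_n(v')|\le Cn|h|+\log\big(1+C|h|\max(\Gamma_j(v),\Gamma_j(v'))\big).
\]
Since $\log^2(1+t)\le Ct^{1-\eps}$ for $t\ge0$, the claim follows from \eqref{moment} with $\beta=1-\eps$.

Now expand
\[
\Erw|\Delta_h^rf_n(E)|^2=\iint\Erw\big[\Delta_h^rg_n(x,E)\,\Delta_h^rg_n(x',E)\big]\,dx\,dx',
\]
and let $\de=|h|^{1-\eps}$. The pairs $(x,x')$ whose orbit segments of length $n$ are at distance less than $\de$ have measure at most $n^2(2\de)^\nu$. By Cauchy--Schwarz and \eqref{onept}, their contribution has the required size.

For any other pair, apply Lemma~\ref{lem:noise}(b) to the two segments, with $\sigma=\de\,e^{-Cn^{1-\kappa}}$. Condition on $X$, and on the values of $Z$ along the segment of $x'$. This fixes $\Delta_h^rg_n(x',E)$, which is $O(n)$. The conditional expectation of $g_n(x,E)$ is
\[
\phi(E)\,\tilde G\big((F(T^jx,E)+X(T^jx))_{j=1}^n\big),
\]
where $\tilde G$ is the convolution of $G_n$ with the Gaussian density of covariance $\sigma^2I$. Each partial derivative of $\tilde G$ of order at most $r$ is bounded by $C_rn\sigma^{-r}$. By the chain rule, the $r$-th derivatives in $E$ of the displayed expression are $O(n^{r+1}\sigma^{-r})$. Hence the integrand is bounded by
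\[
Cn^{r+2}(|h|/\sigma)^r\le e^{Cn^{1-\kappa}}|h|^{\eps r}\le e^{Cn^{1-\kappa}}|h|^{\nu+1}.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:G}]
Let $0<s<\frac{\nu+1}2$. Choose $\eps$ with $(\nu+1)(1-\eps)>2s$, and $r$ as in Lemma~\ref{lem:second}. Put
\[
n(h)=\big\lceil(2+|\log|h||)^{1+\kappa}\big\rceil,\qquad\tilde f_h=f_{n(h)+1}-f_{n(h)}.
\]
As $h\to0$ we have $e^{Cn(h)^{1-\kappa}}=|h|^{-o(1)}$, whereas $e^{-cn(h)}$ decays faster than any power of $|h|$. By Lemma~\ref{lem:second}, the integral
\begin{equation}\label{besov}
\int_{|h|\le1}\|\Delta_h^r\tilde f_h\|_{2}^2\,\frac{dh}{|h|^{2s+b}}
\end{equation}
has finite expectation. So almost surely it is finite for all $R$, all rational $s$, and all $\phi$ in a countable family containing a bump function for each rational ball.

Given a point of $\calO_p$, choose such a $\phi$ which equals $1$ near the point and is supported in $\calO_p$. Then choose $R$ with $\operatorname{supp}\phi\subset\calE_R$. By \eqref{local}, $\|\phi L-\tilde f_h\|_2=O(|h|^{\nu+1})$. Hence \eqref{besov} stays finite when $\tilde f_h$ is replaced by $\phi L$. By scaling,
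\[
\int_{|h|\le1}|e^{ih\cdot\zeta}-1|^{2r}|h|^{-2s-b}\,dh\ge c|\zeta|^{2s}\qquad\text{for }|\zeta|\ge1.
\]
Plancherel's theorem now gives $\phi L\in H^s(\R^b)$.
\end{proof}

\section{Schr\"odinger co-cycles}\label{sec:schr}

In the Schr\"odinger model $\calE=\R$ and $\calO_1=\calO$. So Theorem~\ref{thm:S}(i) is proved, and so is (ii) for $L$; the $C^\alpha$ statement is the Sobolev embedding. By \eqref{Thou}, the distributions $L'$ and $dN$ lie in $H^{-1}(\R)$ and are Hilbert transforms of one another, up to constants. The Hilbert transform preserves Sobolev classes and, by Privalov's theorem, H\"older classes of non-integer order. Its kernel is smooth off the diagonal. Hence $L$ and $N$ have the same local regularity in both scales. This proves (ii), and reduces (iii) to the claim about $N$.

For the remaining statements we need finite intervals whose boundary creates no spurious eigenvalues. Let $H_\La(x)$ be the restriction of $H(x)$ to a finite interval $\La\subset\Z$. We call $\La$ {\em $\eps$-insulated} at $(x,E)$ if it is the union of three consecutive non-empty intervals $I_-,\La^\circ,I_+$ with
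\[
|\det(H_{I_\pm}(x)-E)|\ge\eps^{-1}.
\]

\begin{lem}\label{lem:ins}
Let $\La=[j_-,j_+]$ be $\eps$-insulated at $(x,E)$.
\begin{enumerate}
\item[(a)] If $H_\La(x)\psi=E\psi$ and $\|\psi\|=1$, then $\psi$, extended by zero, satisfies $\|(H(x)-E)\psi\|\le2\eps$. In particular, $\dist(E,\Sigma)\le2\eps$.
\item[(b)] For any sequence $\psi$ on $\Z$ and any $j\in\La^\circ$,
\[
|\psi(j)|\dist(E,\spec H_\La(x))\le\|\one_\La(H(x)-E)\psi\|+\eps\sum_\pm|\psi(j_\pm\pm1)|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $I_-=[j_-,i]$. In (a), the difference equation gives $\psi(i+1)=\det(H_{I_-}-E)\,\psi(j_-)$. So $|\psi(j_-)|\le\eps$, and likewise $|\psi(j_+)|\le\eps$.

For (b), let $w_\pm=\psi(j_\pm\pm1)(H_{I_\pm}-E)^{-1}\de_{j_\pm}$, extended by zero, and put $\tilde\psi=\one_\La\psi-w_--w_+$. Then $\tilde\psi(j)=\psi(j)$. The difference between $(H_\La-E)\tilde\psi$ and $\one_\La(H-E)\psi$ consists only of the values of $w_\pm$ at the inner endpoints of $I_\pm$, each placed at the neighboring site. By Cramer's rule these have modulus at most $\eps|\psi(j_\pm\pm1)|$.
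\end{proof}

Fix a compact interval $\calJ\subset\calO$. For small $\rho>0$ put $n_\rho=|\log\rho|^{1+\kappa}$.

\begin{lem}\label{lem:box}
For each $B\ge1$ there is $B'$ such that the following holds for all small $\rho$. Let $x_0\in\tor^\nu$, $E_0\in\calJ$, and let $I\subset[-n_\rho,n_\rho]$ be an interval. Then there is an interval $\La$, lying in the $B'|\log\rho|$-neighborhood of $I$ and with $I\subset\La^\circ$, which is $\rho^B$-insulated at all $(x,E)$ with $\dist(x,x_0)\le\rho$ and $|E-E_0|\le\rho$.
\end{lem}

We call $\La$ a {\em $(\rho,B)$-box} around $I$ at $(x_0,E_0)$.

\begin{proof}
Let $L_*=\min_\calJ L$, $L=L(E_0)$, $n=\lceil4B|\log\rho|/L_*\rceil$ and $\de=L_*/(40B)$. Note that $e^{2\de n}\le C\rho^{-1/5}$. By Lemma~\ref{lem:LDT}(c), on either side of $I$ and within distance $O(n)$ there is a block of $n$ sites whose transfer matrix at $(x_0,E_0)$ has norm at least $e^{n(L-\de)}$. By Lemma~\ref{lem:LDT}(a), every transfer matrix of length $l\ge0$ at energy $E_0$ has norm at most $Ce^{l(L+\de)}$.

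When we pass to $(x,E)$, each factor changes by at most $\rho^{1/2}$, by (T1). Expanding the product, we find that the matrix of the block changes by at most
\[
\sum_{k\ge1}\binom nk\rho^{k/2}C^{k+1}e^{n(L+\de)}\le C'n\rho^{1/2}e^{n(L+\de)}\le\tfrac14e^{n(L-\de)}.
\]
So one fixed entry keeps modulus at least $\frac14e^{n(L-\de)}\ge\rho^{-B}$. Up to sign this entry is $\det(H_{I'}(x)-E)$, where $I'$ is the block with zero, one or both of its endpoints removed. We take these intervals $I'$ as $I_\pm$.
\end{proof}

By Johnson's theorem \cite{J}, if $E\in\Sigma$ then $H(x)\psi=E\psi$ has a bounded non-zero solution for some $x$. After a translation, $\sup|\psi|\le2|\psi(0)|$. Let $E\in\calJ$, and take a $(\rho,2)$-box around $\{0\}$. By Lemma~\ref{lem:ins}(b) it has an eigenvalue within $4\rho^2$ of $E$, and Lemma~\ref{lem:ins}(a) applies to that eigenvalue. Thus, for all $E\in\Sigma\cap\calJ$ and small $\rho$, there are $x$ and a unit vector $\psi$ with
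\begin{equation}\label{quasi}
\|(H(x)-E)\psi\|\le\rho,\qquad\operatorname{supp}\psi\subset\{|j|\le C|\log\rho|\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:S}(iii)]
The point is that the density of states concentrates near an extremum; compare \cite{HSY}. Pick $E_1$ inside the gap, and let $P(t)=(t-E_0)(t-E_1)$. Then $P(t)\ge c|t-E_0|$ on $\Sigma$. Take $x_0,\psi$ from \eqref{quasi} at $E_0$, and set $f(x)=\langle P(H(x))\psi,\psi\rangle$.

We have $f\ge0$, $f(x_0)\le C\rho$ and $\|f\|_{C^2}\le|\log\rho|^C$. Hence
\[
f(x_0+y)\le f(x_0+y)+f(x_0-y)\le2C\rho+|\log\rho|^C|y|^2 .
\]
So $f\le C'\rho$ on a ball of radius $\rho^{1/2}|\log\rho|^{-C}$. Let $\Pi(x)$ be the spectral projection of $H(x)$ onto $\{|t-E_0|\le C_1\rho\}$, where $C_1=2C'/c$. On this ball Chebyshev's inequality gives $\langle\Pi(x)\psi,\psi\rangle\ge\frac12$, and therefore $\sum_{|j|\le C|\log\rho|}\langle\Pi(x)\de_j,\de_j\rangle\ge\frac12$. Integrating in $x$,
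\[
N(E_0+C_1\rho)-N(E_0-C_1\rho)\ge\rho^{\nu/2}|\log\rho|^{-C}.
\]
But $N$ is constant on one side of $E_0$. If it were $C^\alpha$ near $E_0$, the left-hand side would be $O(\rho^\alpha)$.
\end{proof}

Next we prove a Wegner estimate for two boxes. Let $Q\subset\tor^\nu$ be compact. The {\em edges} of the pair $(\La,Q)$ are the $2|\La|$ numbers obtained by minimizing and maximizing each ordered eigenvalue of $H_\La(x)$ over $x\in Q$. Two pairs $(\La_1,Q_1)$, $(\La_2,Q_2)$ are {\em $\rho$-apart} if $\La_a\subset[-n_\rho,n_\rho]$ and $\operatorname{diam}Q_a\le\rho$ for $a=1,2$, and there are $z_a\in Q_a$ with
\[
\dist(T^iz_1,T^jz_2)\ge\rho^{1/2}\qquad\text{for all }i\in\La_1,\ j\in\La_2.
\]

\begin{lem}\label{lem:weg}
Let $\rho$ be small, and fix two pairs which are $\rho$-apart. The probability that an edge of the first lies within $\eps$ of an edge of the second is at most $\eps\rho^{-2/3}$.
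\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:noise}(a) to the segments $\{T^jz_a\}_{j\in\La_a}$, and let $U$ be the sum of the $U_y$ over the first segment. Since $n_\rho^{1-\kappa}=o(|\log\rho|)$, we have $\|U\|_*\le\rho^{-3/5}$. This also bounds $\|U\|_{C^1}$, up to a constant. So by (T1), $U\ge\frac23$ on $T^iQ_1$ for $i\in\La_1$, and $U\le\frac13$ on $T^jQ_2$ for $j\in\La_2$. By the min-max principle, adding $tU$ with $t>0$ to any potential raises each edge of the first pair by at least $2t/3$. It raises each edge of the second by at most $t/3$.

By rotation invariance of the Gaussian coefficients, $W=W'+\xi U/\|U\|_*$, where $\xi$ is a standard Gaussian independent of $W'$. Given $W'$, two specified edges are within $\eps$ only for $\xi$ in an interval of length $6\eps\|U\|_*$. There are $O(n_\rho^2)$ choices of the two edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}(v)]
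We use the two-box argument of \cite{vDK}. Fix $x$ and take $Q_1=Q_2=\{x\}$. By (T1), any two disjoint intervals in $[-n_\rho,n_\rho]$ give pairs which are $\rho$-apart. By Lemma~\ref{lem:weg} and Borel--Cantelli, almost surely, for all small dyadic $\rho$, the spectra of $H(x)$ on any two such intervals are at distance greater than $2\rho$. By Fubini's theorem, almost surely this holds for a.e.\ $x$.

For such $x$, let $\psi$ be a polynomially bounded solution of $H(x)\psi=E\psi$ with $E\in\calJ$ and $\psi(j_0)\ne0$. Take $B=2$ in Lemma~\ref{lem:box}. For large $|j|$, choose a dyadic $\rho\simeq e^{-|j|/(3B')}$. The $(\rho,2)$-boxes around $\{j_0\}$ and $\{j\}$ are then disjoint. By Lemma~\ref{lem:ins}(b), the first has an eigenvalue within $|j|^C\rho^2\le\rho$ of $E$. So the second has none within $\rho$ of $E$, and the same lemma gives $|\psi(j)|\le|j|^C\rho$. Thus $\psi$ decays exponentially. Since the spectral measures are carried by the energies with a non-zero polynomially bounded solution \cite{Bou,Dam}, the claim follows.
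\end{proof}

\section{Gaps in the spectrum}\label{sec:gaps}

Let $\theta=2\nu+1$. For dyadic $\rho$, there are $O(\rho^{-2\nu}n_\rho^4)$ ways to choose two intervals in $[-n_\rho,n_\rho]$ and two closed dyadic cubes of side $\rho$. By Lemma~\ref{lem:weg} and Borel--Cantelli, almost surely the following holds for all small dyadic $\rho$.

\smallskip
\noindent($*$) {\em If $Q_1,Q_2$ are dyadic cubes of side $\rho$, and $(\La_1,Q_1)$, $(\La_2,Q_2)$ are $\rho$-apart, then no energy lies within $\rho^\theta$ of an edge of both pairs.}

\begin{proof}[Proof of Theorem~\ref{thm:S}(iv)]
If the claim fails, some compact interval $\calJ\subset\calO$ contains a sequence of gaps $(E_-,E_+)$ with lengths $g\to0$. We work far out in this sequence, and constants do not depend on the gap. Let $E$ be the midpoint, so that $\dist(E,\Sigma)=g/2$.

Every scale $\rho$ below is comparable to a fixed positive power of $g$. Every lattice site is $O(|\log g|)$, and so lies in $[-n_\rho,n_\rho]$. By (T1), the eigenvalues of all boxes are Lipschitz in $x$ with constant $|\log g|^C$. Call a vector {\em local} if it is supported within $O(|\log g|)$ of the origin. Call a phase $y$ {\em $\eps$-resonant} if $\|(H(y)-E)\psi\|\le\eps$ for some local unit vector $\psi$.

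\smallskip
{\em Step 1: there is essentially one resonant phase.} Let $\rho$ be dyadic and comparable to a fixed positive power of $g$. We claim that if $y_1,y_2$ are $\rho^\theta$-resonant, then
\begin{equation}\label{unique}
\dist(T^iy_1,T^jy_2)<\rho^{1/2}\qquad\text{for some }i,j=O(|\log g|).
\end{equation}
Fix $B$ with $2\rho^B<g/2$. Let $Q_a\ni y_a$ be a dyadic cube of side $\rho$, and let $\La_a$ be a $(\rho,B)$-box at $(y_a,E)$ around the support of the corresponding vector. Then $H_{\La_a}(y_a)$ has an eigenvalue within $\rho^\theta$ of $E$. By Lemma~\ref{lem:ins}(a), this eigenvalue does not take the value $E$ anywhere on $Q_a$. It therefore stays on one side of $E$, and $(\La_a,Q_a)$ has an edge within $\rho^\theta$ of $E$. By ($*$) the two pairs are not $\rho$-apart, which gives \eqref{unique}.

\smallskip
{\em Step 2: two approximate eigenvectors at one phase.} By \eqref{quasi}, there are phases $x_\pm$ and local unit vectors $\psi_\pm$ with $\|(H(x_\pm)-E_\pm)\psi_\pm\|\le g/8$. Both phases are $g$-resonant. Apply Step~1 with $g^{1/\theta}\le\rho<2g^{1/\theta}$. After replacing $x_\pm$ by iterates and translating $\psi_\pm$, we may assume that $\dist(x_+,x_-)\le g^{1/(3\theta)}$.

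Put $\eps=g^{1/(4\theta)}$ and $x_0=x_+$. Let $\La$ be an $(\eps,8\theta)$-box at $(x_0,E)$ around both supports; it is $g^2$-insulated. By Lemma~\ref{lem:ins}(a), $E$ is not an eigenvalue of $H_\La(x)$ for any $x$ in the $\eps$-ball around $x_0$. So the number $i$ of eigenvalues below $E$ is constant on this ball. Denote the ordered eigenvalues by $e_l(x)$. Since $H_\La(x_\pm)$ has an eigenvalue within $g/8$ of $E_\pm$,
\[
E-g<e_i(x_-)<E<e_{i+1}(x_0)<E+g.
\]
By the Lipschitz bound, both $e_i(x_0)$ and $e_{i+1}(x_0)$ lie within $\eps$ of $E$. Apply Lemma~\ref{lem:ins}(a) to their eigenvectors. We obtain a two-dimensional real space of local vectors on which
\begin{equation}\label{plane}
\|(H(x_0)-E)\psi\|\le4\eps\|\psi\|.
\end{equation}

\smallskip
{\em Step 3: they can be chosen to peak far apart.} This is a variant of the eigenvalue separation argument of \cite{FSW}. Take a unit vector $\psi_1$ in that space, and a site $j_1$ where $|\psi_1|$ is maximal. Take a second unit vector $\psi_2$ in the space with $\psi_2(j_1)=0$, and a site $j_2$ where $|\psi_2|$ is maximal. Since the vectors are local, $|\psi_a(j_a)|\ge|\log g|^{-1}$.

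Put $r_a=(H(x_0)-E)\psi_a$. The Wronskian $\psi_1(j)\psi_2(j+1)-\psi_1(j+1)\psi_2(j)$ vanishes far to the left, and its increments are $\psi_2(j)r_1(j)-\psi_1(j)r_2(j)$. By \eqref{plane} and Cauchy--Schwarz, its modulus never exceeds $8\eps$. Evaluating at $j_1$ gives $|\psi_2(j_1+1)|\le8\eps|\log g|$. The difference equation then yields $|\psi_2(j)|\le C^{1+|j-j_1|}\eps|\log g|$ for all $j$. Hence
\[
|j_1-j_2|\ge c_0|\log g|
\]
for some $c_0>0$.

\smallskip
{\em Step 4: an eigenvalue crosses $E$.} Let $B=\theta(2\theta+4)+1$, and take $B'$ from Lemma~\ref{lem:box}. Choose a dyadic $\rho\simeq g^c$, where $c>0$ is so small that $3B'c<c_0$ and $cB<1/(4\theta)$. Let $\La_a$ be a $(\rho,B)$-box around $\{j_a\}$ at $(x_0,E)$. The two boxes are disjoint. By Lemma~\ref{lem:ins}(b) and \eqref{plane},
\[
\dist(E,\spec H_{\La_a}(x_0))\le(4\eps+2\rho^B)|\log g|\le\rho^\theta,\qquad a=1,2.
\]
Let $Q\ni x_0$ be a dyadic cube of side $\rho$. By (T1), the pairs $(\La_1,Q)$ and $(\La_2,Q)$ are $\rho$-apart. By ($*$), one of them has no edge within $\rho^\theta$ of $E$. Consequently the range over $Q$ of one of its eigenvalues, call it $f$, contains $[E-\rho^\theta,E+\rho^\theta]$.

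\smallskip
{\em Step 5: the contradiction.} Pick $y_1\in Q$ with $f(y_1)=E$, and let $Q'$ be the open cube of radius $\rho^{\theta+1}$ centered at $y_1$. On $Q\cap Q'$ the Lipschitz bound gives $|f-E|<\rho^\theta$. So $f-E$ takes both signs on $Q\setminus Q'$. Because $\nu\ge2$, this set is connected. Hence $f(y_2)=E$ for some $y_2\in Q\setminus Q'$.

By Lemma~\ref{lem:ins}(a), both $y_1$ and $y_2$ are $2\rho^B$-resonant, and $2\rho^B\le(\rho^{2\theta+4})^\theta$. Step~1, at the scale $\rho^{2\theta+4}$, gives $\dist(T^iy_1,T^jy_2)<\rho^{\theta+2}$ for some $i,j=O(|\log g|)$. However, $\rho^{\theta+1}\le\dist(y_1,y_2)\le\rho$. By (T1), $\dist(T^iy_1,T^jy_2)$ is therefore at least $\rho^{\theta+1}|\log g|^{-C}$ if $i=j$, and at least $|\log g|^{-C}-\rho|\log g|^C$ if $i\ne j$. Both bounds exceed $\rho^{\theta+2}$, a contradiction.
\end{proof}

The assumption $\nu\ge2$ entered this argument only through the connectedness of $Q\setminus Q'$. For one frequency an eigenvalue can cross $E$ at a single point. Two such crossings with opposite slopes are what opens the gaps in \cite{GS3}.

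\section{Large coupling}\label{sec:large}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
Let $V=V_0+W$. We restrict to the event that $\|V\|_\infty$ and the Lipschitz constant of $V$ are at most $R$. Write the energy as $\la E$, so that $A=\Phi(\la(V-E))$. A product of $m$ matrices $\Phi(v_j)$ with all $|v_j|\ge t\ge2$ has norm at least $(t-1)^m$. This settles the case $|E|\ge R+1$.

Now let $|E|\le R+1$ and $\mu\le\la\le2\mu$, with $\mu\ge2$ dyadic. We repeat the proof of Proposition~\ref{prop:defect}(a), treating $\la$ as an additional parameter. The entries lie in $\calK_{C\mu}$, and the constant in \eqref{moment} is polynomial in the size of that set. The noise amplitude only increases, to $\la\sigma$. So \eqref{expD} holds with $\mu^{Cm}$ in place of $e^{Cm}$. The same replacement bounds the Lipschitz constant of the sum of defects in $(x,E,\la)$, and hence the size of the net.

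It follows that, outside an event of probability $\mu^{-m}$, the sum in \eqref{sumD} is at most $Cm\log\mu$ for all $x,E,\la$, where $C$ is not random. These probabilities are summable over $m\ge1$ and dyadic $\mu$. As in \eqref{poly}, we conclude that almost surely, for all large $\la$,
\[
L_m-L\le Cm^{-\eta}\log\la\qquad\text{for all }m\ge1.
\]
Fix $m$ with $Cm^{-\eta}\le\frac14$.

For $x\ne y$ we have $\Prob(V(x)=V(y))=0$. So almost surely all level sets of $V$ are null, and there is $\eps>0$ with $|\{|V-E|<\eps\}|\le\frac1{10m}$ for all $E$. Then $S_m\ge m\log(\la\eps-1)$ on a set of measure at least $\frac9{10}$, and $S_m\ge0$ elsewhere. Hence $L_m\ge\frac34\log\la$, and so $L\ge\frac12\log\la$, for large $\la$.

Finally, for each fixed $\la>0$ the coefficients $\la a_k$ satisfy \eqref{ak}, so Theorem~\ref{thm:S} applies to $\la V_0+\la W$. The exceptional events in its proof are jointly measurable in $(W,\la)$. Fubini's theorem gives the remaining assertions.
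\end{proof}

\end{document}
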